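# The mean-field limit to the Vlasov–Maxwell system for charges of radius $N^{-1/2+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional relativistic Vlasov–Maxwell system from $N$ rigid charges with independent initial data, self-interaction included, for radii down to $N^{-1/2+\varepsilon}$. The best previous exponent was $1/12$. The charges may now be much smaller than their mean spacing. Trajectories converge at almost the central-limit rate, and the electromagnetic field converges uniformly. For the latter statement the exponent $1/2$ is optimal. The same proof derives the Vlasov–Poisson system with cutoff $N^{-1/2+\varepsilon}$, where the best previous exponent was $5/12$.

## 1. Introduction

### 1.1 The model

Write $v(p)=p/\sqrt{1+|p|^2}$, $F=(E,B)$ and $\mathcal L(u)F=E+u\times B$. The Vlasov–Maxwell system is
$$\partial_tf+v\cdot\nabla_xf+\mathcal L(v)F\cdot\nabla_pf=0,$$
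$$\partial_tE-\operatorname{curl}B=-\mathbf j,\quad \partial_tB+\operatorname{curl}E=0,\quad \operatorname{div}E=\varrho,\quad \operatorname{div}B=0,$$
where $\varrho=\int f\,dp$ and $\mathbf j=\int vf\,dp$.

A *smooth solution* on $[0,T]$ is one for which $f$ is smooth and compactly supported, $f_0$ is a probability density, and $F$ is bounded with all its derivatives. For data in this class, such a solution exists as long as the momentum support stays bounded [GS]. The recent preprint [O] asserts global existence for all such data of finite energy. Our proof does not use it.

Let $\eta\in C_c^\infty(B(0,2))$ be even and nonnegative with integral one. Put $\eta_r=r^{-3}\eta(\cdot/r)$ and $\mathcal C(x)=x/(4\pi|x|^3)$. The particle system is
$$\dot X_i=v(P_i),\qquad \dot P_i=\mathcal L(\dot X_i)F_N(t,X_i),\qquad 1\le i\le N. \tag{1.1}$$
Here $F_N=(E_N,B_N)$ solves Maxwell's equations with
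$$(\varrho_N,\mathbf j_N)=\frac1N\sum_{j=1}^N(1,\dot X_j)\,\eta_r(x-X_j),$$
$$E_N(0)=\eta_r*(E_0-\mathcal C*\varrho_0)+\mathcal C*\varrho_N(0),\qquad B_N(0)=\eta_r*B_0 .$$
For $\eta=\chi*\chi$ this is the Abraham model with form factor $\chi$, studied in [G, L]. The field $F_N$ is then the field averaged over a charge centred at $x$. For fixed $N$ and $r$, Duhamel's formula expresses $F_N$ through the past trajectories with smooth kernels, so Picard iteration gives a unique global solution, as in [G].

The initial data $z_i=(x_i,p_i)$ are independent with law $f_0$. Let $\Phi_t(z)=(X^z(t),P^z(t))$ be the characteristic flow of the **unregularized** solution $(f,F)$. Set
$$(\bar X_i,\bar P_i)=\Phi_t(z_i),\qquad \Delta_i=\sup_{t\le T}\big(|X_i-\bar X_i|+|P_i-\bar P_i|\big).$$

### 1.2 Previous results

Golse [G], following Braun–Hepp and Dobrushin, proved the mean-field limit at fixed $r$. The limit is then a regularized equation. Lazarovici [L] reached the true Vlasov–Maxwell system for $r=N^{-\gamma}$ with $\gamma<1/12$. He assumes less smoothness than we do, together with a uniform density bound for the regularized solutions. To my knowledge this is the best known exponent. In that range a typical charge overlaps more than $N^{3/4}$ others.

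For the three-dimensional Vlasov–Poisson system, the cutoff $N^{-\gamma}$ was treated for:

- $\gamma<1/3$ by Lazarovici–Pickl [LP];
- $\gamma<7/18$ by Grass [Gr];
- $\gamma<5/12$ by Feistl-Held–Pickl [FP].

Results without cutoff include monokinetic data [S], the two-dimensional Coulomb force [DJ], and sub-Coulomb forces with vanishing noise [NN].

### 1.3 Results

**Theorem 1.** *Let $(f,F)$ be a smooth solution on $[0,T]$ and let $\varepsilon,\delta>0$. For all sufficiently large $N$ and all*
$$N^{-1/2+\varepsilon}\le r\le N^{-\varepsilon},$$
*the following hold with probability at least $1-(Nr^2)^{-2}$:*
$$\Big(\frac1N\sum_i\Delta_i^2\Big)^{1/2}\le N^\delta\big(N^{-1/2}+r^2\big), \tag{1.2}$$
$$\max_i\Delta_i\le N^\delta\big((Nr)^{-1/2}+r^2\big), \tag{1.3}$$
$$\|F_N-F\|_{L^\infty([0,T]\times\mathbb R^3)}\le N^\delta\Big(\frac1{Nr^2}+\frac1{\sqrt{Nr}}+r^2\Big). \tag{1.4}$$

The paths $(\bar X_i,\bar P_i)$ are independent, with law $f_t$ at time $t$. Thus (1.3) gives propagation of chaos on path space, and convergence of the empirical measure to $f_t$. For $r\ll N^{-1/3}$ the total volume of the charges tends to zero.

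**The exponent $1/2$ is optimal for uniform convergence of the field.** The flux of $E_N$ through the sphere of radius $2r$ about $X_1(t)$ is at least $1/N$. The flux of $E$ is $O(r^3)$. Hence, for every configuration and every time,
$$\|E_N(t)-E(t)\|_\infty\ge\frac1{16\pi Nr^2}-Cr .$$
So for $r=N^{-\gamma}$ with $\gamma>0$, the fields converge uniformly in probability **if and only if** $\gamma<1/2$. For $1/3<\gamma<1/2$, the rate (1.4) is optimal up to the factor $N^\delta$.

**Theorem 2.** *Let $f$ be the global solution [P] of the Vlasov–Poisson system with field $E=\pm\mathcal C*\varrho$ and initial probability density $f_0\in C_c^\infty(\mathbb R^6)$. Let $\mathcal C_r$ be odd, Lipschitz, and equal to $\pm\mathcal C$ for $|x|\ge r$, with*
$$|\mathcal C_r(x)|\le C(|x|+r)^{-2},\qquad|\nabla\mathcal C_r(x)|\le C(|x|+r)^{-3}.$$
*Then, for every $T$, Theorem 1 holds for the system $\dot X_i=P_i$, $\dot P_i=E_N(t,X_i)$, where $E_N=N^{-1}\sum_j\mathcal C_r(\cdot-X_j)$.*

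We do not remove the cutoff. Weak convergence of the empirical measure may well hold for smaller radii, and that question is not settled here.

### 1.4 Method

Two particles passing at distance $b$ with relative speed $d$ exchange momentum of order $1/(N(b+r)d)$. When $r\ll N^{-1/3}$, slow encounters displace some particles by much more than $r$. Their later encounters cannot be predicted from the characteristics. The proof deals with this in three steps.

1. We give each particle one of finitely many tolerances, by a rule that accounts for cascades of slow encounters.
2. We cover each unknown trajectory by short pieces of characteristics. This bounds the time it spends near other particles.
3. The slowest pairs cannot be treated as perturbations. We control them by approximate conservation of their momentum.

All estimates are made on time-integrated forces, which removes the loss of a derivative in the radiation field.

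The anisotropic Gronwall argument comes from [LP]. Sorting particles by their encounters comes from [Gr, FP]. The Liénard–Wiechert decomposition was used for this problem in [L].

**Conventions.** Constants $C,c>0$ may depend on $T,\varepsilon,\delta,\eta$ and the solution. We take $N$ large. The bounds $o(1)$ and $N^{o(1)}$ are uniform in $r$ and in all indices and times. We put
$$q=Nr^2,\qquad\lambda=(\log N)^{2/3}.$$
Thus $e^{\lambda T}=N^{o(1)}$ and $\log N=o(\lambda^2)$.

## 2. The impulse of one charge on another

Call a path $Y\in C^2([0,t])$, $t\le T$, *admissible* if $|Y|,|\ddot Y|\le C$ and $|\dot Y|\le c_*<1$, with fixed constants. Extend it by $Y(0)$ to negative times. Let $F[Y]$ be the retarded field of a unit point charge on this path. Its initial value is $(\mathcal C(\cdot-Y(0)),0)$.

Given $(\tau,x)$, define the retarded time $s$ and the quantities $R,n,u$ by
$$R=\tau-s=|x-Y(s)|,\qquad n=(x-Y(s))/R,\qquad u=\dot Y(s).$$
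Then $R\asymp|x-Y(\tau)|$. The Liénard–Wiechert formula [J, Ch. 14] reads
$$F[Y]=K_u\big(R(n-u)\big)+\frac{\mathbf m(n,u)\ddot Y(s)}{R}\mathbf 1_{s>0}+\frac{\mathbf c(n,\dot Y(0^+))}{\tau}\,\delta_0\big(\tau-|x-Y(0)|\big). \tag{2.1}$$
The electric parts of the three kernels are
$$K^E_u(x)=\frac{(1-|u|^2)x}{4\pi(|x|^2-|u\times x|^2)^{3/2}},\quad \mathbf m^Ea=\frac{n\times((n-u)\times a)}{4\pi(1-n\cdot u)^3},\quad \mathbf c^E=\frac{n\times(n\times u)}{4\pi(1-n\cdot u)}.$$
Their magnetic parts are $u\times K_u^E$, $n\times\mathbf m^E$ and $n\times\mathbf c^E$. We call the terms of (2.1) the velocity, radiation and shock terms. The shock comes from the jump of the velocity at time zero. Note that $K_u$ is odd and homogeneous of degree $-2$.

Put $F^r[Y]=\eta_r*F[Y]$. Let $H$ be the vacuum solution with data $\eta_r*(E_0-\mathcal C*\varrho_0,B_0)$. It is bounded and Lipschitz, uniformly in $r$. By linearity,
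$$F_N=H+\frac1N\sum_jF^r[X_j],\qquad \eta_r*F=H+\int F^r[X^z]f_0(z)\,dz. \tag{2.2}$$
Since $\eta$ is even, $\|\eta_r*F-F\|_\infty\le Cr^2$.

The mollified shock is bounded by $CS(\tau,x-Y(0))$, where
$$S(\tau,x)=\tau\int_{\mathbb S^2}\eta_r(x-\tau\omega)\,d\omega,\qquad S\le\frac C{r(\tau+r)},\qquad\int S\,dx=4\pi\tau. \tag{2.3}$$

We record two averaging facts. First, let $D=|x|+r$ and
$$\kappa(D)=D^{-3}\big(1+\mathbf 1_{D\le5r}\log N\big).$$
Then $\eta_r*|\cdot|^{-k}(x)\le CD^{-k}$ for $k=1,2$, and for $\alpha\ge1/N$,
$$\int\eta_r(y)\min\{|x-y|^{-2},\alpha|x-y|^{-3}\}\,dy\le C\min\{D^{-2},\alpha\kappa(D)\}. \tag{2.4}$$
For $|x|\ge4r$ this follows from $|x-y|\asymp D$. For $|x|<4r$, integrate in polar coordinates about $x$.

Second, for admissible $X$, let $\tau_0(y)$ solve $\tau=|X(\tau)-y-Y(0)|$, with $\tau_0=\infty$ if there is no solution in $[0,t]$. The difference of the two sides has derivative in $[1-c_*,1+c_*]$. Hence, for $\psi\ge0$,
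$$\int\eta_r(y)\frac{\psi(\tau_0)}{\tau_0}\mathbf 1_{\tau_0\le t}\,dy\asymp\int_0^t\psi(\tau)\,S(\tau,X(\tau)-Y(0))\,d\tau. \tag{2.5}$$

The *impulse* of $Y$ on $X$ is
$$I_t[X,Y]=\int_0^t\mathcal L(\dot X)F^r[Y](\tau,X(\tau))\,d\tau .$$

**Lemma 3.** *Let $X,Y$ be admissible and $D=|X-Y|+r$. Then*
$$|I_{t_2}[X,Y]-I_{t_1}[X,Y]|\le C\int_{t_1}^{t_2}D^{-2}d\tau+\frac C{D(0)}, \tag{2.6}$$
$$|I_t[X,Y]+I_t[Y,X]|\le\frac Cr+\frac C{r^2}\int_0^t|\dot X-\dot Y|\,d\tau. \tag{2.7}$$
*In particular, $|I_t[X,X]|\le C/r$.*

*Proof.* The mollified velocity and radiation terms are $O(D^{-2})$. When $\tau_0$ is finite, $\tau_0\asymp|X(0)-y-Y(0)|$. So by (2.5) the shock contributes at most $C/D(0)$. This proves (2.6).

Suppose $\tau\ge C_1D(\tau)$, with $C_1$ large. Then $s\ge0$ at all points $x=X(\tau)-y$ with $|y|\le2r$. Therefore $R(n-u)=x-Y(\tau)+O(R^2)$ and $u=\dot Y(\tau)+O(R)$. The first two terms of (2.1) then sum to $K_{\dot Y(\tau)}(x-Y(\tau))+O(1/R)$.

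At the remaining times $D^{-2}\le C(\tau+r)^{-2}$, whose integral is $O(1/r)$. Hence
$$I_t[X,Y]=\int_0^t\mathcal L(\dot X)(\eta_r*K_{\dot Y})(X-Y)\,d\tau+O(1/r).$$
The kernel $\eta_r*K_u$ is odd, and it and its $u$-derivative are $O(r^{-2})$. This gives (2.7). ∎

**Lemma 4 (stability).** *Let $X,\bar X,Y,\bar Y$ be admissible on $[0,t]$. Suppose that $X,\bar X$ have the same initial position and velocity, and likewise $Y,\bar Y$. Suppose*
$$|\dot X-\dot{\bar X}|\le\beta_X:=\sigma e^{\lambda(\tau-T)},\qquad|\dot Y-\dot{\bar Y}|\le\beta_Y:=\sigma'e^{\lambda(\tau-T)},$$
*where $N^{-1/2}\le\sigma,\sigma'\le c$ and $c$ is small. Put $\beta=\beta_X+\beta_Y$, $D=|X-Y|+r$, $\bar D=|\bar X-\bar Y|+r$, and*
$$h_\tau(D)=\min\{D^{-2},\lambda^{-1}\beta(\tau)\kappa(D)\}+\beta(\tau)D^{-2},$$
$$\psi(\tau)=\beta_X(\tau)+\mathbf 1_{t-\tau\le C\beta_X(t)/\lambda}.$$
*Then*
$$\begin{aligned}|I_t[X,Y]-I_t[\bar X,\bar Y]|\le{}&C\int_0^t\big(h_\tau(D)+h_\tau(\bar D)\big)\,d\tau\\&+C\int_0^t\psi\,\big(S(\tau,X-Y(0))+S(\tau,\bar X-Y(0))\big)\,d\tau.\end{aligned} \tag{2.8}$$

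*Proof.* Fix the mollification variable $y$ and replace $X,\bar X$ by $X-y,\bar X-y$. For almost every $y$, neither path meets its source. We estimate the unmollified impulses and average over $y$ at the end.

Put $\alpha=\int_0^\tau\beta$. Then $\alpha\le\min(\tau,1/\lambda)\beta$, and likewise for $\alpha_X=\int_0^\tau\beta_X$. Let $s(\tau)$ be the retarded time along $X$, and set $W=Rn=X(\tau)-Y(s(\tau))$. Bars denote the same quantities for the other pair.

The function $\tau-s-|X(\tau)-Y(s)|$ increases in $\tau$ and decreases in $s$, at rates comparable to one. For $s\le\tau$ it differs from its barred version by at most $\alpha(\tau)$. Consequently $s'\asymp1$, $|W'|\le C$, and
$$|s-\bar s|+|W-\bar W|\le C\alpha(\tau),\qquad|\tau(s)-\bar\tau(s)|\le C\alpha\big(\tau(s)\wedge\bar\tau(s)\big). \tag{2.9}$$
Here $\tau(s)$ is the inverse function of $s(\tau)$.

*Velocity term.* If $s$ and $\bar s$ have the same sign, then $|u-\bar u|\le\beta+C\alpha\le C\beta$. By homogeneity, the two forces differ by at most
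$$C\min\{R^{-2},\alpha R^{-3}\}+C\beta R^{-2},$$
plus the same expression in $\bar R$.

*The light cone of $Y(0)$.* By symmetry, assume $\tau_0\le\bar\tau_0$ and $\tau_0\le t$. The signs of $s,\bar s$ differ only on $[\tau_0,\bar\tau_0\wedge t]$. The equations for $\tau_0,\bar\tau_0$ involve the sources only through $Y(0)$. Hence this interval has length at most
$$C\alpha_X(\tau_0)\le C\tau_0\beta_X(\tau_0).$$
On it $R,\bar R\asymp\tau_0$, so the velocity terms contribute at most $C\beta_X(\tau_0)/\tau_0$.

The shock impulse is $\mathcal L(\dot X)\mathbf c/(\tau_0(1-n\cdot\dot X))$, evaluated at $\tau_0$. If $\bar\tau_0\le t$, the two shock impulses differ by at most $C\beta_X(\tau_0)/\tau_0$. Otherwise they differ by at most $C/\tau_0$, and $t-\tau_0\le C\alpha_X(t)$. In all cases these contributions are at most $C\psi(\tau_0)/\tau_0$.

*Radiation term.* In the variable $s$, this impulse is
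$$\int_0^{s(t)_+}G(s)\dot u(s)\,ds,\qquad G=\mathbf g(n,u,\dot X)/R,$$
where $\mathbf g$ is smooth and $G$ is evaluated at $\tau(s)$. We have $|G'|\le CR^{-2}$. By (2.9),
$$|G(s)-\bar G(s)|\le C\beta\big(\tau(s)\wedge\bar\tau(s)\big)\,(R^{-2}+\bar R^{-2}).$$

By symmetry, assume $\bar s(t)\le s(t)$ and $s(t)>0$. Put $s_1=\bar s(t)_+$ and $\tau_1=\tau(s_1)$. If $s_1>0$, integration by parts gives
$$\int_0^{s_1}(G\dot u-\bar G\dot{\bar u})=G(u-\bar u)\big|_{s_1}-\int_0^{s_1}G'(u-\bar u)+\int_0^{s_1}(G-\bar G)\dot{\bar u}.$$
The last two terms are at most $C\int_0^t\beta(R^{-2}+\bar R^{-2})\,d\tau$.

The interval $[s_1,\tau_1]$ has length $R(\tau_1)$, and $R(\tau)\le CR(\tau_1)$ on it. So the boundary term is at most
$$C\beta(s_1)/R(\tau_1)\le C\int_{s_1}^{\tau_1}\beta R^{-2}\,d\tau .$$

It remains to bound the unbarred impulse on $[\tau_1,t]$. Since $\bar s(t)\le s(\tau_1)\le\bar s(\tau_1)+C\alpha(\tau_1)$, we have $t-\tau_1\le C\alpha(\tau_1)$. This part is therefore at most
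$$C\sup_{\tau\le t}\frac\alpha R\le C\int_0^t\Big|\Big(\frac\alpha R\Big)'\Big|\,d\tau\le C\int_0^t\beta R^{-2}\,d\tau .$$

Now average over $y$, using (2.4) and (2.5). ∎

## 3. Encounters of characteristics

Fix a closed ball $\Omega\subset\mathbb R^6$ containing the unit neighbourhood of $\operatorname{supp}f_0$. The flow $\Phi_t$ preserves volume and is uniformly bi-Lipschitz on $\Omega$. For $z,z'\in\Omega$ put
$$d(z,z')=|z-z'|,\qquad b(z,z')=\min_{[0,T]}|X^z-X^{z'}|.$$
For a closed interval $I\subset[0,T]$, possibly a point, define the tube
$$A_I(z,d,b)=\{z'\in\Omega:\ |z'-z|\le d,\ \min_I|X^z-X^{z'}|\le b\}.$$
We omit $I$ when $I=[0,T]$.

**Lemma 5.**

*(a) Let $\bar y=X^z-X^{z'}$ and $d=|z-z'|$. There is $c_0>0$ such that, if $|y-\bar y|+|\dot y-\dot{\bar y}|\le c_0d$ on $[0,t]$, then*
$$|\{\tau\le t:|y(\tau)|\le b\}|\le Cb/d\qquad\text{for all }b>0.$$

*(b) $|A_I(z,d,b)|\le Cb^2d^3(d|I|+b\wedge d)$. In particular $|A(z,d,b)|\le Cb^2d^4$.*

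*(c) In any ball of radius $w$ centred in $\Omega$, the set $\{z':b(z,z')\le b\}$ has volume at most $Cb^2w^4$.*

*Proof.* (a) We have $|\bar y|+|\dot{\bar y}|\asymp d$ and $|\ddot{\bar y}|\le Cd$. We may assume $b\le c_0d$. Split $[0,t]$ into boundedly many short intervals. If $|y|\le b$ somewhere in one of them, then $|\dot{\bar y}|\ge cd$ at that time. So a fixed component of $\dot y$ is at least $cd/2$ on the whole interval, which proves the claim.

(b) If $b\ge d$, use the bound $Cd^6$. Otherwise take a grid in $I$ of mesh $b/d$. Each point of the tube satisfies $|X^z-X^{z'}|\le Cb$ and $|P^z-P^{z'}|\le Cd$ at some grid time. By volume preservation, each grid time accounts for volume at most $Cb^3d^3$.

(c) Let $z''$ be the centre and $d=|z-z''|$. The case $b\ge w$ is trivial, and the case $d\le w$ follows from (b). So let $b<w<d$. Each $z'$ in the set satisfies $|X^z-X^{z'}|\le Cb$ during a time at least $cb/d$. At such times $|X^z-X^{z''}|\le Cw$, and by (a) the times with this property have measure at most $Cw/d$. At each of them, the relevant points $z'$ have volume at most $Cb^3w^3$. Apply Fubini's theorem. ∎

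We will often use the following consequence of dyadic summation. If $|\{\tau:D(\tau)\le b\}|\le Cb/d$ for all $b$, then
$$\int D^{-k}\,d\tau\le\frac C{d\,(\min D)^{k-1}},\qquad k=2,3. \tag{3.1}$$

## 4. Levels and the good event

### 4.1 Definitions

Let $\Lambda=N^\theta$ with $\theta=\min(\varepsilon,\delta)/100$, so that $q\ge\Lambda^{200}$. Define
$$\sigma_k=\Lambda^{k+1}(N^{-1/2}+r^2),\qquad w_k=\frac\Lambda{Nr\sigma_k},\qquad d_*=\frac{\Lambda^3}{\sqrt{Nr}}.$$
Let $L\ge0$ be the least integer with $\sigma_L\ge\Lambda(Nr)^{-1/2}$. Then $L\le1/\theta$, $\sigma_L=o(1)$, and
$$\sigma_0\le r,\qquad N\sigma_0^2\ge\Lambda^2,\qquad w_L\le d_*,\qquad\sigma_L\le d_*/\Lambda\ \text{ if }L\ge1. \tag{4.1}$$

Write $d_{ij}=d(z_i,z_j)$ and $b_{ij}=b(z_i,z_j)$. Distinct particles are **twins** if $d_{ij}\le d_*$. Let $\mathcal N_i$ be the set of $j\ne i$ that are not twins of $i$.

For $1\le k\le l\le L$, two particles are **$(k,l)$-linked** if
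$$d_{ij}\le w_{k-1}\quad\text{and}\quad\big[\,b_{ij}\le8(r+\sigma_l)\ \text{ or }\ b_{ij}d_{ij}\le rw_{k-1}\,\big].$$
If $L\ge1$, twins are also declared $(L,L)$-linked. These relations are symmetric in $i,j$.

A **chain of level $k_0$ from $i_0$** consists of distinct indices $i_0,\dots,i_m$, with $m\ge1$, and integers
$$1\le k_0<\dots<k_{m-1}=k_m\le L,$$
such that $i_a$ and $i_{a+1}$ are $(k_a,k_{a+1})$-linked for every $a<m$.

The **level** $\ell(i)$ is the largest level of a chain from $i$, or $0$ if there is none. The **tolerance** of $i$ is $\sigma(i)=\sigma_{\ell(i)}$. Twins have level $L$.

**Lemma 6.** *Let $k=\ell(i)$ and $j\in\mathcal N_i$. Then either $d_{ij}>w_k$, or*
$$b_{ij}>8\max\{\sigma(i),\sigma(j)\}\quad\text{and}\quad b_{ij}d_{ij}>rw_k .$$

*Proof.* Suppose both alternatives fail. Then $k<L$, because $w_L\le d_*$. Also $i,j$ are $(k+1,l)$-linked with $l=\max\{k+1,\ell(j)\}$.

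If $l=k+1$, the pair is a chain of level $k+1$ from $i$. Otherwise take a chain of level $l$ from $j$. Every index in it has level at least $l$: use a tail of the chain, or the reversed last link. So it does not contain $i$, and prepending $i$ gives a chain of level $k+1$. Both cases contradict $\ell(i)=k$. ∎

### 4.2 The good event

Put $\bar F_N=H+N^{-1}\sum_jF^r[\bar X_j]$.

**Proposition 7.** *With probability at least $1-q^{-2}$, the following hold for all $z\in\Omega$, $b,d\ge1/N$, $I$, $t\le T$, $x$ and $i$.*

**(G0)** *No particle has two twins.*

**(G1)** $\#\{j:z_j\in A_I(z,d,b)\}\le CNb^2d^3(d|I|+b\wedge d)+N^{o(1)}$.

**(G2)** *For $1\le l\le L$,*
$$\#\{j:\ \ell(j)=l,\ z_j\in A(z,d,b)\}\le N^{o(1)}\big(1+b^2d/\sigma_l^2\big).$$

**(G3)** $N^{-1}\sum_jS(t,x-x_j)\le C$, *and* $\|\bar F_N-\eta_r*F\|_\infty\le N^{o(1)}\big(q^{-1}+(Nr)^{-1/2}\big)$.

**(G4)** $\displaystyle\Big|\frac1N\sum_{j\in\mathcal N_i}I_t[\bar X_i,\bar X_j]-\int I_t[\bar X_i,X^{z'}]f_0(z')\,dz'\Big|\le N^{o(1)}\frac{\sigma(i)}\Lambda$.

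*Proof.* (G0) fails with probability at most $CN^3d_*^{12}=C\Lambda^{36}q^{-3}=o(q^{-2})$.

For fixed parameters, we show that each remaining estimate fails with probability $O(e^{-c\log^2N})$. A union bound over polynomially many parameters then suffices. For (G1) and (G2), use dyadic $b,d\le C$ and a grid of mesh $N^{-10}$ for $z$ and the endpoints of $I$; this only changes constants. The summands in (G3) and (G4) are Lipschitz in $t,x$ with constants polynomial in $N$, and those in (G3) are $O(N^{-2})$ for $|x|\ge N$.

We use Bernstein's inequality in the following form. If $U_j$ are i.i.d. with $|U_j|\le m$ and $\mathbb E|U_j|^2\le V$, then outside an event of the stated probability,
$$\Big|\frac1N\sum_jU_j-\mathbb EU_1\Big|\le C\Big(\sqrt{V/N}\,\log N+\frac mN\log^2N\Big).$$

*(G1).* This follows from Lemma 5(b) and the boundedness of $f_0$.

*(G3).* By (2.1), (2.3) and the boundedness of $\varrho$, both kinds of summand satisfy $m\le Cr^{-2}$ and $V\le C/r$. Their means are given by (2.3) and (2.2).

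*(G4).* Fix $i$ and $k$, and condition on $z_i$. Write $b,d$ for $b(z_i,z'),d(z_i,z')$. By (2.6), Lemma 5(a) and (3.1),
$$|I_t[\bar X_i,X^{z'}]|\le\frac C{(b+r)d}.$$
Truncate this variable to the set $\{(b+r)d>rw_k\}$. Then $m\le C/(rw_k)=CN\sigma_k/\Lambda$. Dyadic summation with Lemma 5(b) gives $V\le C\log N$. The truncation changes the mean by at most
$$C\sum_{\substack{b,d\le C\text{ dyadic}\\ bd\le Crw_k}}bd^3\le Crw_k=\frac{C\Lambda}{N\sigma_k}\le\frac{C\sigma_k}\Lambda .$$
Since $N^{-1/2}\le\sigma_k/\Lambda$, the truncated sum over $j\ne i$ obeys the claimed bound with $\sigma_k$, for all $i$ and $k$ simultaneously.

Now take $k=\ell(i)$. By Lemma 6, the truncation removes no $j\in\mathcal N_i$. Deleting a possible twin from the truncated sum costs at most $m/N$.

*(G2).* We first bound the expected number of chains. Let $e_k$ be the supremum over the starting point of
$$\sum N^m f_0^{\otimes m}\{(z_1,\dots,z_m)\text{ satisfying the links}\},$$
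where the sum is over lengths $m$ and level sequences with $k_0=k$.

By Lemma 5(b), the points $(k,l)$-linked to a given point have measure at most $C(r+\sigma_l)^2w_{k-1}^4$, apart from twins. For the second linking condition, this comes from summing $(rw_{k-1}/d)^2d^4$ over dyadic $d\le w_{k-1}$. Hence
$$e_k\le CNw_{k-1}^4\Big((r+\sigma_k)^2+\sum_{l>k}(r+\sigma_l)^2e_l\Big)+CNd_*^6\,\mathbf 1_{k=L}.$$
If $e_l\le1/(N\sigma_l^2)$ for all $l>k$, the inner sum is at most $Cr^2$. In that case
$$N\sigma_k^2e_k\le\frac{C\Lambda^8}q\Big(\frac1{N\sigma_k^2}+\frac1q\Big)+\frac{C\Lambda^{22}}{q^2}=o(1).$$
Downward induction on $k$ gives
$$\sum_{k\ge l}e_k\le\frac1{N\sigma_l^2}. \tag{4.2}$$

Fix $l$ and $A=A(z,d,b)$, and put $w=\Lambda^5/(Nr\sigma_l)$. Each link of a chain of level $l$ has $d_{ij}\le w$. So the chain stays within distance $Lw$ of its starting point. Also
$$Nw^3\sigma_l^2\le\Lambda^{15}q^{-3/2}\le1. \tag{4.3}$$

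Split the labels deterministically into $M=\lceil Nb^2(d\wedge w)^4\rceil\le N$ classes, each of size at most $2N/M$. Fix a class. By Lemma 5(b,c), the expected number of its points in the intersection of $A$ with a ball of radius $3Lw$ is $O(1)$. After a union bound over centres, every ball of radius $2Lw$ contains at most $C\log^2N$ such points.

By (4.2), the expected number $\mu$ of level-$l$ chains starting from a point of this class in $A$ is at most $Cb^2d^4/(M\sigma_l^2)$. Chains on disjoint sets of labels are independent. So the probability of finding $n$ disjoint ones is at most $\mu^n/n!$, as in the Erdős–Tetali lemma [ET]. We may therefore assume there are at most $6\mu+\log^2N$ disjoint ones.

Among the level-$l$ points of the class in $A$, choose a maximal subset with mutual distances greater than $2Lw$. Their chains are disjoint, and the balls of radius $2Lw$ around them cover all these points. Summing over the classes bounds the count in (G2) by
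$$CM\log^2N\,(\mu+\log^2N)\le C\log^4N\,\big(b^2d^4/\sigma_l^2+1+Nb^2dw^3\big).$$
Now use (4.3). ∎

## 5. Proof of Theorem 1

Fix initial data satisfying (G0)–(G4). The rest of the proof is deterministic. Put
$$\beta_i(t)=\sigma(i)e^{\lambda(t-T)}.$$
Let $t_*\le T$ be the largest time such that $|P_i-\bar P_i|\le\beta_i$ on $[0,t_*]$ for every $i$. On this interval,
$$|\dot X_i-\dot{\bar X}_i|\le\beta_i,\qquad|X_i-\bar X_i|\le\beta_i/\lambda. \tag{5.1}$$
In particular, positions are bounded and speeds are bounded away from one. Since $e^{\lambda T}=N^{o(1)}$,
$$N^{o(1)}\sigma(i)/\Lambda=o(\beta_i(t)). \tag{5.2}$$
Steps 1–5 take place on $[0,t_*]$ and show that $t_*=T$.

### Step 1. The field is bounded

For every $t$, $x$ and $b\ge r$,
$$\#\{j:|X_j(t)-x|\le b\}\le CNb^3+N^{o(1)}, \tag{5.3}$$
and likewise for $\bar X_j$. Indeed, suppose the ball contains a particle $j_0$ of level $l$. Then all level-$l$ particles in the ball have initial data in $A_{\{t\}}(z_{j_0},C,C(b+\sigma_l))$. If $\sigma_l\le b$, use (G1). Otherwise $l\ge1$, and (G2) applies.

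Dyadic summation gives
$$\frac1N\sum_j(|X_j(t)-x|+r)^{-2}\le C+N^{o(1)}/q\le C. \tag{5.4}$$

Let $m(t)=\sup_{s\le t}\|F_N(s)\|_\infty$, which is finite, and put $m=0$ at negative times. We have $|\ddot X_j(s)|\le Cm(s)$. For any $a>0$, the radiation term in (2.1) is therefore at most
$$Cm(t-R)/R\le C\big(a\,m(t)+m(t-a)\big)R^{-2}.$$
By (2.2), (5.4) and (G3),
$$m(t)\le C+Ca\,m(t)+Cm(t-a).$$
Fix $a$ with $Ca\le1/2$ and iterate. This gives $m(t_*)\le C$. Hence all the paths $X_i$ are admissible.

### Step 2. A single encounter

For $j\in\mathcal N_i$, put $D_{ij}=|X_i-X_j|+r$ and $\bar D_{ij}=|\bar X_i-\bar X_j|+r$. We claim that
$$|\{\tau:D_{ij}\le b\}|\le\frac{Cb}{d_{ij}},\qquad\frac1N\int_0^{t_*}D_{ij}^{-2}\,d\tau\le\frac{C\sigma(i)}\Lambda, \tag{5.5}$$
and likewise for $\bar D_{ij}$.

If $L\ge1$, all deviations are at most $C\sigma_L\le Cd_{ij}/\Lambda$, so Lemma 5(a) gives the first bound. If $L=0$, then $\bar D_{ij}\le3D_{ij}$, and we apply Lemma 5(a) to the characteristics.

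For the second bound, Lemma 6 and (5.1) give $d_{ij}\min D_{ij}\ge rw_{\ell(i)}/2$. Now use (3.1).

### Step 3. Time spent near other particles

For every interval $I\subset[0,t_*]$ and every $b\ge r$, we claim that
$$\frac1N\sum_{j\in\mathcal N_i}|\{\tau\in I:D_{ij}\le b\}|\le Cb^3|I|+N^{o(1)}b^2\frac{\sigma(i)}\Lambda, \tag{5.6}$$
and likewise for $\bar D_{ij}$. Here $b$ may be much smaller than the tolerances.

Group the particles $j$ by their level $l$ and by the dyadic scale $d/2<d_{ij}\le d$. There are $O(\log N)$ groups. For one group put
$$a=\max\{b,\ \sigma_l,\ N^{-1/2}d^{-2}\},\qquad n=\lceil\sigma(i)/a\rceil,$$
and split $I$ into $n$ equal intervals $J$. For each $J$ there is $z_J\in\Omega$ with
$$|z_J-z_i|\le Cd,\qquad|X_i-X^{z_J}|\le Ca\ \text{ on }J.$$

If $n=1$, take $z_J=z_i$. If $n\ge2$, then $\sigma(i)>r$, so $L\ge1$ and $\sigma(i)\le d_*\le d$. In that case take the characteristic through $(X_i,P_i)$ at the left endpoint of $J$. It has $|z_J-z_i|\le C\sigma(i)$, so its velocity differs from $\dot X_i$ by at most $C\sigma(i)$. This suffices, since $|J|\le Ta/\sigma(i)$.

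Every $j$ of the group with $D_{ij}\le b$ somewhere on $J$ thus has $z_j\in A_J(z_J,Cd,Ca)$. There are three cases.

- If $a=b$, (G1) gives at most $CNb^2d^3(d|J|+b)+N^{o(1)}$ such particles. Each counts for a time at most $\min\{|J|,Cb/d\}$. So the first part of this count contributes at most $Cb^3d^3|J|$ to (5.6).
- If $a=N^{-1/2}d^{-2}$, then $Na^2d^4=1$, and (G1) gives at most $N^{o(1)}$ such particles.
- If $a=\sigma_l>b$, then $l\ge1$, and (G2) gives at most $N^{o(1)}$ such particles.

The terms $Cb^3d^3|J|$ sum to at most $Cb^3|I|$. It remains to account for $N^{o(1)}$ particles on each $J$.

If $n=1$, each contributes at most $Cb^2\sigma(i)/\Lambda$, by the second bound in (5.5). If $n\ge2$, the first bound in (5.5) gives a total of
$$N^{o(1)}\frac{\sigma(i)}a\,\frac b{Nd}\le N^{o(1)}\frac{\sigma(i)\,b}{\sqrt N}\le N^{o(1)}b^2\frac{\sigma(i)}\Lambda .$$
Here we used $a^2\ge bN^{-1/2}d^{-2}\ge N^{-1}d^{-2}$ and $b\sqrt N\ge\Lambda$. This proves (5.6). For $\bar D_{ij}$, use $n=1$ and $z_J=z_i$ throughout.

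### Step 4. All forces except that of a twin

Put $Q_i(t)=N^{-1}I_t[X_i,X_{i'}]$ if $i$ has a twin $i'$, and $Q_i=0$ otherwise. We claim that
$$P_i(t)-\bar P_i(t)=Q_i(t)+o(\beta_i(t)). \tag{5.7}$$

By (2.2), the quantity $P_i-\bar P_i-Q_i$ is the sum of five terms. Four of them are $o(\beta_i(t))$, by (5.2) and $\lambda\to\infty$:

- The difference of the impulses of $H$ along $X_i$ and $\bar X_i$ is at most $C\int_0^t\beta_i\le C\beta_i(t)/\lambda$.
- The impulse of $\eta_r*F-F$ along $\bar X_i$ is at most $Cr^2\le C\sigma_0/\Lambda$.
- The self-impulse is at most $C/(Nr)\le C\sigma_0/\Lambda$, by Lemma 3.
- The sampling error is bounded in (G4).

The fifth term is
$$\frac1N\sum_{j\in\mathcal N_i}\big(I_t[X_i,X_j]-I_t[\bar X_i,\bar X_j]\big).$$
Apply Lemma 4 with $\beta_X=\beta_i$ and $\beta_Y=\beta_j$. By (G3), the second line of (2.8) sums to at most $C\int_0^t\psi\le C\beta_i(t)/\lambda$. It remains to bound $N^{-1}\sum_j\int_0^th_\tau(D_{ij})\,d\tau$. The barred sum is treated identically.

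*Particles with $\ell(j)\le\ell(i)$.* Here $\beta\le2\beta_i$. Split $[0,t]$ into at most $\lambda T+1$ intervals of length at most $1/\lambda$, and apply (5.6) at each dyadic scale $b\in[r,C]$. We have $h_\tau(b)\le Cb^{-2}$ and $\sum_bb^3\kappa(b)\le C\log N$. So the sum is at most
$$C\Big(\frac{\log N}\lambda+1\Big)\int_0^t\beta_i\,d\tau+N^{o(1)}\frac{\sigma(i)}\Lambda=o(\beta_i(t)).$$

*Particles with $\ell(j)=l>\ell(i)$.* Here $h_\tau(D)\le N^{o(1)}\min\{D^{-2},\sigma_lD^{-3}\}$. By (G2), only $N^{o(1)}$ of these particles have $b_{ij}\le8\sigma_l$. We bound their contributions by (5.5).

Group the others dyadically, with $b_{ij}\asymp b$ and $d_{ij}\asymp d$. They satisfy $D_{ij}\ge b_{ij}/2$. By (5.5) and (3.1), each contributes at most
$$N^{o(1)}\min\Big\{\frac{\sigma(i)}\Lambda,\ \frac{\sigma_l}{Nb^2d}\Big\}.$$
By (G2), a group therefore contributes at most
$$N^{o(1)}\Big(\frac{\sigma(i)}\Lambda+\frac1{N\sigma_l}\Big)\le N^{o(1)}\frac{\sigma(i)}\Lambda .$$
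There are $O(\log^2N)$ groups. This proves (5.7).

### Step 5. Twins

Suppose $t_*<T$. Then for some $i$,
$$|P_i(t_*)-\bar P_i(t_*)|=\beta_i(t_*)=:\beta_* .$$
By (5.7), $i$ has a twin $j$, and $|Q_i(t_*)|=(1+o(1))\beta_*$. Both particles have level $L$, and each is the only twin of the other. The definition of $L$ gives
$$\frac1{Nr}=o(\beta_*^2). \tag{5.8}$$

If $d_{ij}\ge4\beta_*/c_0$, Lemma 5(a) applies to $X_i-X_j$. Then (2.6) and (3.1) give $|Q_i(t_*)|\le C/(Nr\beta_*)=o(\beta_*)$, a contradiction.

Hence $d_{ij}\le C\beta_*$, and so $|\dot X_i-\dot X_j|\le C\beta_*$ on $[0,t_*]$. By (2.7),
$$|Q_i+Q_j|\le\frac C{Nr}+\frac{C\beta_*}q=o(\beta_*).$$
Put $p=P_i-P_j$ and $\bar p=\bar P_i-\bar P_j$. Applying (5.7) to both particles gives
$$p=\bar p+2Q_i+o(\beta_*).$$

Let $t_1=\max\{0,t_*-\lambda^{-1/2}\}$. Since $|\dot{\bar p}|\le Cd_{ij}\le C\beta_*$,
$$p(s)-p(s')=2\big(Q_i(s)-Q_i(s')\big)+o(\beta_*)\qquad\text{for }s,s'\in[t_1,t_*]. \tag{5.9}$$
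Either $t_1=0$ or $\beta_i(t_1)=e^{-\sqrt\lambda}\beta_*$. In both cases $Q_i(t_1)=o(\beta_*)$. Therefore $|p(t_*)-p(t_1)|\ge\beta_*$, and one endpoint $s_0\in\{t_1,t_*\}$ has $|p(s_0)|\ge\beta_*/2$.

We have $\dot X_i-\dot X_j=\mathsf Mp$, where $\mathsf M$ is an average of $Dv$ over bounded momenta. This matrix is symmetric, with eigenvalues in $[c_1,1]$ for some $c_1>0$.

Move from $s_0$ into $[t_1,t_*]$ until the first time $s_1$ with $|p(s_1)-p(s_0)|=c_1\beta_*/4$. Between $s_0$ and $s_1$,
$$\frac{p(s_0)}{|p(s_0)|}\cdot(\dot X_i-\dot X_j)\ge\frac{c_1\beta_*}4 .$$
So the integral of $(|X_i-X_j|+r)^{-2}$ over this interval is at most $C/(r\beta_*)$. By (2.6) and (5.8),
$$|Q_i(s_1)-Q_i(s_0)|\le\frac C{Nr\beta_*}=o(\beta_*).$$
This contradicts (5.9).

Thus $t_*=T$, and $\Delta_i\le2\sigma(i)$ for all $i$. Since $\sigma_L\le\Lambda^2((Nr)^{-1/2}+r^2)$, we obtain (1.3). By (G2) with $b=d=C$, at most $N^{o(1)}\sigma_l^{-2}$ particles have level $l\ge1$. Hence
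$$\frac1N\sum_i\sigma(i)^2\le\sigma_0^2+N^{-1+o(1)}\le2\sigma_0^2,$$
which gives (1.2).

### Step 6. Convergence of the field

Let $e(t)=\sup_{s\le t}\|F_N(s)-F(s)\|_\infty$, with $e=0$ at negative times. Compare (2.1) for $X_j$ and $\bar X_j$ at the same space-time point.

The two paths have the same initial data. So their shocks coincide, and their retarded times have the same sign. Moreover $|s-\bar s|\le C\sigma_L$. When these times are positive, the equations of motion give
$$|\ddot X_j(s)-\ddot{\bar X}_j(\bar s)|\le C\big(e(s)+\sigma_L\big).$$

Put $D=|x-X_j(t)|+r$ and $\bar D=|x-\bar X_j(t)|+r$. Use (2.4), and split the radiation term at $R=a$ as in Step 1. This gives
$$\begin{aligned}|F^r[X_j]-F^r[\bar X_j]|(t,x)\le{}&C\min\{D^{-2},\sigma_L\kappa(D)\}+C\min\{\bar D^{-2},\sigma_L\kappa(\bar D)\}\\&+C\big(a\,e(t)+e(t-a)\big)D^{-2}.\end{aligned}$$
Average over $j$ using (5.3) and (5.4). Then add the bound (G3) and the mollification error. Since $(Nr)^{-1/2}+r^2\le\sigma_L$, we find
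$$e(t)\le N^{o(1)}(\sigma_L+q^{-1})+Ca\,e(t)+Ce(t-a).$$
Fix $a$ with $Ca\le1/2$ and iterate. This gives $e(T)\le N^{o(1)}(\sigma_L+q^{-1})$, which implies (1.4). ∎

## 6. Proof of Theorem 2

Take $v(p)=p$, $B=0$, $H=0$, $S=0$ and $F^r[Y](t,x)=\mathcal C_r(x-Y(t))$. Replace $\eta_r*F$ by $\mathcal C_r*\varrho$. Then (2.2) holds. By oddness,
$$|\mathcal C_r*\varrho-E|(x)\le C\int_{|y|\le r}|y|^{-2}|\varrho(x-y)-\varrho(x)|\,dy\le Cr^2 .$$

The restriction $c_*<1$ was needed only for retarded fields, so any fixed bound on the speeds now suffices. Lemma 3 follows from the size and oddness of $\mathcal C_r$. Lemma 4 follows from
$$|\mathcal C_r(x)-\mathcal C_r(x')|\le C\min\{D^{-2},|x-x'|D^{-3}\},\qquad D=\min\{|x|,|x'|\}+r .$$

The limiting field is bounded and Lipschitz, and its flow preserves volume. So Sections 3 and 4 apply unchanged. Section 5 applies with the radiation and shock terms absent. The sign of the force was never used. ∎
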